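# Kinetic limit and thermalization time of the one-dimensional diatomic Toda lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alternating masses break the integrability of the Toda chain, and simulations indicate a thermalization time $T_{eq}\propto\Delta m^{-2}$. We prove this law from the equations of motion, for fluctuations about thermal equilibrium. Let the temperature $\varepsilon$ tend to zero, with $\Delta m=\varepsilon^\nu$ and $\nu>0$ small. We show that the correlations of the mode energies satisfy the weak form of an explicit linearized three-phonon Boltzmann equation. This holds on every bounded interval of the kinetic time $\Delta m^2\varepsilon t$, uniformly in the thermodynamic limit. It gives matching upper and lower bounds, $T_{eq}\asymp\Delta m^{-2}\varepsilon^{-1}$. The relaxation on this scale is incomplete: infinitely many combinations of mode energies remain frozen, so full equipartition takes longer.

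## I. Introduction

Since the experiment of Fermi, Pasta, Ulam, and Tsingou (FPUT) [1], anharmonic chains have been used to ask how reversible dynamics produces thermal equilibrium. Numerical work supports a simple rule for large chains: the thermalization time is inversely proportional to the square of the distance from integrability.

Fu, Zhang, and Zhao [2] tested this rule on the Toda chain with masses $1\pm\Delta m/2$ and observed $T_{eq}\propto\Delta m^{-2}$. Pezzi *et al.* [3] found that diatomic chains with mass ratio below 3 have resonances between two acoustic waves and one optical wave. They formally derived kinetic equations and predicted equipartition. A recent review [4] still treats the inverse-square law as conditional on a statistical closure, with numerical support in the case of perturbed Toda chains.

Rigorous results stop short of the kinetic time $T_{\rm kin}$. Averaging in the Gibbs measure gives lower bounds on relaxation times for FPUT chains [5,6] and for diatomic chains with a large mass ratio [7]. Kinetic limits are known for Schrödinger equations in three or more dimensions [8,9]. For the FPUT-$\beta$ chain, Vassilev and Wu [10] justify the first-order kinetic prediction up to about $T_{\rm kin}^{2/3}$, before any finite fraction of the energy has moved. Reference [11] surveys these results.

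Here we reach arbitrary multiples of $T_{\rm kin}$ for the diatomic Toda chain near equilibrium. The main step is to show that phonons leaving a collision do not return to influence the mode energies. Long before their next collision, these phonons radiate long sound waves. No signal can overtake those waves, so the radiation cannot be reabsorbed.

The proof also uses several established ideas. These are $L^2$ estimates in the invariant measure [5,8], Laguerre expansions for exponential interactions [12], a Bloch–Nordsieck dressing [13], Kato smoothing [14], and equilibrium propagation bounds [15].

Section II introduces the model, and Sec. III identifies the perturbation strength and the collision operator. Section IV defines the observables and proves the estimates we need. The results are proved in Sec. V and discussed in Sec. VI.

## II. The model

Write $\Delta=\Delta m$. On a ring of $N\equiv2\pmod 4$ particles, with bond stretches $r_j$, the Hamiltonian is

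$$H=\sum_j\Big[\frac{p_j^2}{2m_j}+\frac{e^{2r_j}-2r_j-1}{4}\Big],\qquad m_j=1+(-1)^j\frac\Delta2 .$$

We use the invariant measure with density proportional to $e^{-H/\varepsilon}$, in which all $r_j,p_j$ are independent. The energy density is $\varepsilon+O(\varepsilon^2)$.

Put $g=\sqrt\varepsilon$, $y_j=(e^{2r_j}-1)/2g$, and $w_j=p_j/(g\sqrt{m_j})$. These variables have mean zero and variance one. With $(\nabla w)_j=w_{j+1}/\sqrt{m_{j+1}}-w_j/\sqrt{m_j}$, they obey

$$\dot y_j=(1+2gy_j)(\nabla w)_j,\qquad \dot w_j=\frac{y_j-y_{j-1}}{\sqrt{m_j}}.\tag{1}$$

The linear part of (1) has $2N$ orthonormal modes $z_\theta=\bar z_{-\theta}$, labelled by $\theta\in(\pi/N)\mathbb Z$ modulo $2\pi$. Substitution shows that the coefficient of $y_j$ in $z_\theta$ is $(2N)^{-1/2}e^{-2i\theta j-i(-1)^j\varphi_\theta}$, and that

$$\varphi_\theta=\tfrac12\arctan\Big(\tfrac\Delta2\tan2\theta\Big),\qquad
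\omega_\theta^2=\frac{2}{m_1m_2}\Big(1-\frac{\cos2\theta}{\cos2\varphi_\theta}\Big).$$

The frequency $\omega_\theta$ has the sign of $\sin\theta$. The optical modes are those with $\sin^2\theta>1/2$, and the gap lies at odd multiples of $\pi/4$.

Everywhere $\omega_\theta=2\sin\theta+O(\Delta)$. Away from the gap we have, with all derivatives,

$$\omega_\theta=2\sin\theta+O(\Delta^2),\qquad \varphi_\theta=\tfrac\Delta4\tan2\theta+O(\Delta^3).\tag{2}$$

The dispersion relation, and its derivative, give for the group velocity $v=\frac12\,d\omega/d\theta$

$$\cos4\theta=P(\omega):=1-2\omega^2+\tfrac12m_1m_2\omega^4,\qquad v^2\le1-\tfrac14m_1m_2\omega^2.\tag{3}$$

Four modes share each value of $\theta$ modulo $\pi/2$. The two acoustic frequencies differ by $2|\omega|$, and all other pairs differ by at least $c\Delta$. At the gap we continue each mode along its own branch. Frequencies and eigenvectors then have $r$th derivatives $O(\Delta^{-r})$, and smoothness will always refer to this continuation.

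The long sound waves are $\vartheta=q$ and $\vartheta=\pi+q$ with $q$ small. They have $\omega_\vartheta=\pm2q+O(q^3)$ and

$$z_\vartheta=\sqrt{2/N}\,\phi_\pm[e^{-2iqj}]+O(q),\qquad \phi_\pm[G]:=\tfrac12\sum_jG(j)\,(y_j\pm\sqrt{m_j}\,w_j).\tag{4}$$

By (3), their speed, 1, is the largest group velocity.

## III. Definition of perturbation strength

### A. The generator

Observables evolve by the unitary group $U(t)=e^{t\mathcal L}$. The variable $e^{2r_j}/4\varepsilon$ has a gamma distribution. Its orthonormal Laguerre polynomials $P_n$ satisfy

$$DP_n=2gnP_n+\sqrt{n[1+4g^2(n-1)]}\,P_{n-1},\qquad D=(1+2gy)\partial_y,$$

and $D+D^*=y$.

Mapping $P_n$ to the normalized Hermite polynomial on each site identifies $L^2$ with a Fock space. We refer to this as the Gaussian picture. Its quanta count polynomial degree, and the dynamics remains classical.

Let $b_j$ lower the Laguerre index, let $d_j=\partial/\partial w_j$, and let $\mathcal N$ be the number operator. Then, exactly,

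$$\mathcal L=\sum_j(\nabla d^*)_j\Big[\sqrt{1+4g^2b_j^*b_j}\;b_j+2g\,b_j^*b_j\Big]-\text{h.c.}$$

Only occupied sites contribute. Hence, uniformly in $N$,

$$\mathcal L=\mathcal L_0+g\mathcal A+g^2\mathcal B+O(g^4\mathcal N^4),$$

where $\mathcal B$ is quartic.

Let $a_\theta^*$ create the mode $z_\theta$, so that $\mathcal L_0=i\sum\omega_\theta a_\theta^*a_\theta$. We have $\mathcal A=\mathcal A_+-\mathcal A_+^*$ with $\mathcal A_+=\sum_j[\mathcal L_0,b_j^{*2}]\,b_j$, that is,

$$\mathcal A_+=\frac i{\sqrt N}\sum(\omega_1+\omega_2)\,\gamma_{012}\,a_1^*a_2^*a_0 .\tag{5}$$

Here $\gamma_{012}$ vanishes except in two cases:

$$2^{3/2}\gamma_{012}=\begin{cases}\cos(\varphi_0-\varphi_1-\varphi_2),&\theta_0\equiv\theta_1+\theta_2\pmod\pi\quad\text{(normal)},\\ -i\sin(\varphi_0-\varphi_1-\varphi_2),&\theta_0\equiv\theta_1+\theta_2+\frac\pi2\pmod\pi\quad\text{(umklapp)}.\end{cases}$$

We call mode 0 the parent and modes 1, 2 the children, and we put $\Omega=\omega_1+\omega_2-\omega_0$.

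The reflection $\mathcal P:(y_j,w_j)\mapsto(y_{-1-j},w_{-j})$ anticommutes with $\mathcal L$. It sends $a_\theta^*$ to $e^{2i\theta}a_{-\theta}^*$, so it fixes every product $a^*_\theta a^*_{-\theta}$ and both modes with $q=0$.

### B. Resonances and the collision operator

At $\Delta=0$, the expressions $\sin\theta_1+\sin\theta_2\pm\sin(\theta_1+\theta_2)$ factorize. A normal process is therefore resonant only if one of its frequencies vanishes. The umklapp amplitude is $O(\Delta)$ by (2), so the effective perturbation strength is $\Delta\sqrt\varepsilon$.

With $\theta_3=-\theta_0$ and $s_i=\sin\theta_i$, the limiting umklapp resonances are the *triads*

$$\theta_1+\theta_2+\theta_3\equiv\sigma\frac\pi2\pmod{2\pi},\qquad s_1+s_2+s_3=0,\qquad\sigma=\pm1 .$$

We need three elementary facts about them.

**(T1)** Given $\theta_1$ and $\sigma$, there is one unordered pair of partners $\{\theta_2,\theta_3\}$ if $\sigma s_1\le\sqrt3-1$, and none otherwise. Indeed, the sum-to-product formula for $s_2+s_3$ gives the condition $s_1^2\le2(1-\sigma s_1)$. The identity $\sum s_i^2+2\sigma s_1s_2s_3=1$ also gives

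$$s_2s_3=\frac{2s_1^2-1}{2(1-\sigma s_1)}.\tag{6}$$

Thus, away from the gap, each triad has exactly one optical member.

**(T2)** Only finitely many triads contain two equal velocities $\cos\theta_i$. Equality requires $\theta_1=\pm\theta_2$. The minus sign is impossible, and the plus sign gives $2\sin\theta_1+\sigma\cos2\theta_1=0$.

**(T3)** If no $s_i$ vanishes, then $\sum_i\omega_i/(1-v_i)=2\sum_i\cot(\theta_i/2)\ne0$. To see this, let $e_1,e_2,e_3$ be the elementary symmetric functions of the three cotangents. The triad conditions read

$$e_3-e_1=\pm(e_2-1),\qquad e_1(1+e_2)+e_3(e_2-3)=0 .$$

If $e_1=0$, then $e_2\le0$. Hence $e_3=0$ and $e_2=1$, a contradiction.

For even functions put $[h]=\sum_i2s_ih(\theta_i)$ and $(f,h)=\int fh\,d\theta/2\pi$. The linearized collision operator $\mathcal C$ is defined by

$$(f,\mathcal Ch)=\frac1{192\pi}\sum_{\sigma}\iint[f]\,[h]\;\prod_{i=1}^3\tan^2 2\theta_i\;\,\delta(2s_1+2s_2+2s_3)\,d\theta_1d\theta_2 .\tag{7}$$

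## IV. Physical quantities and analytical method

### A. Observables and conventions

The energy of a travelling mode is $\varepsilon|z_\theta|^2$. For a real, even, bounded, piecewise continuous weight $f$, define

$$Q_f=\frac1{2\sqrt N}\sum_\theta f(\theta)\big(|z_\theta|^2-1\big),\qquad R_{h,f}(t)=\langle Q_f,U(t)Q_h\rangle .$$

Thus $R_{h,f}$ is the linear response of $Q_h$ to an initial excess of mode energy with profile $f$. For a threshold $\xi\in(0,1)$, let $T_{eq}(f,\xi)$ be the first time at which $R_{f,f}(t)\le\xi R_{f,f}(0)$.

Up to $O(g)$ in $L^2$, $Q_f$ is the vector $(2\sqrt N)^{-1}\sum f(\theta)a_\theta^*a_{-\theta}^*|0\rangle$. We use the same symbol for both. In particular, $R_{h,f}(0)\to(h,f)$.

From now on $\Delta=\varepsilon^\nu$ and $\varepsilon\to0$. We set

$$\ell=\ln\frac1g,\quad \eta=\Delta^{60},\quad \kappa=g^2\Delta^{-20},\quad M=\lceil3/\nu\rceil,$$
$$T_0=g^{-2}\ell^2,\quad t_*=g^{-2}\Delta^{-3},\quad N_0=g^{-2}\Delta^{-8}.$$

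Constants $c,C$ may depend on $\nu$ and on the weights. The letter $p$ denotes absolute exponents. We fix $\nu_0>0$ so small that, for $\nu<\nu_0$, each of the finitely many factors $\eta^{-p}$ below is less than $g^{-1/1000}$. Errors smaller than every power of $g$ are called *negligible* and are dropped.

Let $\Xi_0$ consist of the multiples of $\pi/4$ and the members of the triads in (T2). Let $\Xi_{n+1}$ consist of $\Xi_n$ and its partners. These sets are finite and symmetric. The test space $\mathcal D$ consists of the real, even, smooth functions vanishing near $\Xi_{3M+10}$. It is dense among even $L^2$ functions.

Fix $h\in\mathcal D$. By compactness there are symmetric compact sets $K_0=\operatorname{supp}h,\dots,K_{3M+10}$, all disjoint from $\Xi_0$, such that $K_{n+1}$ is a neighborhood of $K_n$ and of its partners. Let $\chi_K$ be a smooth even cutoff, equal to 1 on $K_{3M+9}$ and supported in $K_{3M+10}$.

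Quanta in $K_{3M+10}$ are called *hard*. Sound quanta with $0<|q|\le2\eta$ are called *soft*. A vector is *admissible* if it has at most $C$ hard quanta, all in $K_{3M+8}$, at most $C\Delta^{-9}$ soft quanta, and no others. Operator norms are taken after compression to $\mathcal N\le\Delta^{-10}$, with a bounded number of hard quanta.

### B. The light cone

**Lemma 1.** *Suppose two Gibbs-distributed solutions agree initially on an interval of length $L\ge g^{-2}$, and let $0\le t\le t_*$. Outside an event of probability $O(L^{-\infty})$, their difference at time $t$, at distance $d$ inside the interval, is at most*
$$L^2\exp\big[-g^{1/2}(d-t-g^{1/6}t\ln^4L)\big].$$

*Proof.* The variables in (1) have exponential tails, and their time derivatives are quadratic. By stationarity and a union bound, both solutions stay below $\ln^4L$ on the interval up to time $t_*$, with the stated probability.

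Let $\mathsf M_s(k)$ be the Bloch matrix of the harmonic propagator, with $k=2\theta$. Its spectral decomposition and (3) give $\|\partial_k\mathsf M_s\|\le s+C/\Delta$. Duhamel's formula gives $\|\partial_k^2\mathsf M_s\|\le Cs^2$ for $s\geq 1$ and $|\operatorname{Im}k|\le1/s$.

Take $s=g^{-1/4}$ and $\operatorname{Im}k=\pm g^{1/2}$, and iterate. In $\ell^2$ with weight $e^{\pm g^{1/2}j}$, the harmonic propagator is then bounded by $C\exp[g^{1/2}(1+g^{1/5})t]$.

The difference of the solutions, restricted to the interval, obeys the harmonic equation with sources at the two ends and a perturbation of norm $Cg\ln^4L$. Gronwall's inequality finishes the proof. ∎

For smooth weights vanishing near the gap, $R_{h,f}(t)$ is a sum, over separations $x$, of covariances of quadratic densities with rapidly decaying coefficients. By Lemma 1 and resampling, the terms with $|x|\ge g^{-2}\Delta^{-4}$ are $O(|x|^{-\infty})$. By coupling, the other terms agree up to negligible errors on all rings with $N\ge N_0$. We may therefore assume $N_0\le N\le N_0+4$.

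### C. Removal of nonresonant terms

Let $\chi$ be smooth and even, equal to 1 on $[-1,1]$ and supported in $[-2,2]$. Let $\mathcal H_+$ be the umklapp part of (5) with its kernel multiplied by $\chi(\Omega/\eta)\prod_i\chi_K(\theta_i)$. Put $\mathcal H_-=\mathcal H_+^*$ and $\mathcal H=\mathcal H_+-\mathcal H_-$.

With $\alpha=\chi_K\omega$, the coupling to sound is

$$\mathcal V=\frac i{\sqrt{2N}}\sum_{\vartheta\ \rm soft}\ \sum_\theta\chi(q/\eta)\,\alpha(\theta-q/2)\,\zeta_\vartheta\,a^*_{\theta-q}a_\theta,\qquad\zeta_\vartheta=a_\vartheta^*+a_{-\vartheta}.\tag{8}$$

The $\zeta_\vartheta$ commute, since they are multiplication operators in the Gaussian picture. Finally, let $Z=\sum_{\rm soft}|q|\,a_\vartheta^*a_\vartheta$. Call a kernel *regular* if its $r$th derivatives are $O(\eta^{-p(r+1)})$.

**Lemma 2.** *There are an operator $\mathcal T=1+O(g^{1/2})$ and a real, odd, regular function $\Sigma$ on the hard modes with the following property. Put $\mathcal L_1=\mathcal L_0+ig^2\sum\Sigma_\theta a_\theta^*a_\theta$. For admissible $u$,*

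$$\|\mathcal L\mathcal Tu-\mathcal T(\mathcal L_1+g\mathcal V+g\mathcal H)u\|\le Cg^2\Delta^4\|u\|+Cg\Delta^{-20}\|Zu\|.\tag{9}$$

*Proof.* The normally ordered cubic and quartic operators below conserve $\theta$ modulo $\pi/2$. They carry the prefactors $N^{-1/2}$ and $N^{-1}$, respectively, and contain both creators and annihilators. By Cauchy–Schwarz, each is bounded by $C\mathcal N^2$ times the supremum of its kernel.

*Cubic terms.* Besides $\mathcal H$ and $\mathcal V$, we retain two skew-adjoint terms.

The first, $\mathcal V_0$, consists of the terms $q=0$ of (8). These modes are empty in $u$, so $\|\mathcal V_0u\|\le CN^{-1/2}\|u\|$.

The second, $\mathcal V'$, has creation kernel $i\omega_0\gamma_{012}\prod_i\chi(\omega_i/\omega_*)$. Here $\omega_*$ is a constant much smaller than all hard frequencies. The factor $\omega_0$ gives $\|\mathcal V'u\|\le C\Delta^{-20}\|Zu\|$. Both contributions are allowed by (9).

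Subtract these four terms from $\mathcal A$, and divide the remaining creation kernel by $-i\Omega$. Only triples whose parent, or both of whose children, can occur in an admissible vector matter. Near such triples $|\Omega|\ge c\Delta$, except in four cases.

1. Near a triad, the numerator contains $1-\chi(\Omega/\eta)$.
2. If one child is a long wave and the other two modes are nearby hard modes, $\Omega$ is $q$ times a nonvanishing smooth function. The numerator vanishes at $q=0$, by the choice (8).
3. If the parent is a long wave and the children are nearly opposite, with $|\omega_i|\ge\omega_*/2$, then $\Omega$ again has a simple zero at $q=0$, by (3). The numerator vanishes there too.
4. If all three frequencies are below $\omega_*$, the quotient is $-\gamma_{012}$.

The quotient is therefore regular. Cut it off smoothly and evenly outside a neighborhood of these triples, and let $S$ be the corresponding skew-adjoint operator. Then $S$ commutes with $\mathcal P$, and $\mathcal K:=\mathcal A+[\mathcal L_0,S]$ equals $\mathcal H+\mathcal V+\mathcal V_0+\mathcal V'$ on admissible vectors.

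*Second order.* Put $\mathcal M=\mathcal B+\frac12[\mathcal A+\mathcal K,S]$. This is a sum of quadratic and quartic terms with regular kernels. It is skew-adjoint and anticommutes with $\mathcal P$.

Let $\mathcal M'$ be the part of $\mathcal M$ that changes the total frequency by at most $\epsilon:=g^{1/2}$. Solve $[\mathcal L_0,S']=\mathcal M'-\mathcal M$, so that $\|S'\|\le g^{-1/2}\eta^{-p}$. With $\mathcal T=1+gS+g^2(\frac12S^2+S')$, expansion gives

$$\mathcal L\mathcal T=\mathcal T(\mathcal L_0+g\mathcal K+g^2\mathcal M')+O(g^{5/2}\eta^{-p}).$$

On hard modes the quadratic part of $\mathcal M'$ is diagonal. Multiplied by $\chi_K$, it defines $i\Sigma$, and $\Sigma$ is odd by reflection. On sound modes the quadratic part vanishes at $q=0$, again by reflection. Its soft part therefore contributes at most $g^2\eta^{-p}\|Zu\|$.

It remains to show that the quartic part of $\mathcal M'$ is small. Consider pairs with $4(\theta_1+\theta_2)\equiv k\pmod{2\pi}$, where $|k|\le\pi$, and with $|\omega_1+\omega_2-e|\le\epsilon$. By (3) and the cosine addition formula, $|\Pi(\omega_1)|\le C\epsilon$, where

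$$\Pi(\omega)=[P(\omega)-P(e-\omega)]^2+2(1-\cos k)P(\omega)P(e-\omega)-\sin^2k .$$

The coefficient of $\omega^8$ is comparable to $k^2$, and that of $\omega^6$ is $ce^2+O(k^2)$. Suppose $k^2+e^2\ge\epsilon^{1/2}$. The Remez inequality then confines $\omega_1$ to at most eight intervals of length $C\epsilon^{1/16}$. By (3), such pairs form a fraction $O(\epsilon^{1/32})$ of the pairs with this $k$.

Schur's test now bounds by $\eta^{-p}\epsilon^{1/64}$ the $2\to2$ terms whose incoming pair has $k^2+e^2\ge\epsilon^{1/2}$. The same bound holds for the $1\leftrightarrow3$ terms: fix one child, and discard the fraction $O(\epsilon^{1/4})$ of choices for which the other two have $|k|<\epsilon^{1/4}$.

In the remaining $2\to2$ terms, modes with $|\omega|\le\epsilon^{1/8}$ are also controlled by Schur's test. Otherwise, the separation of the branches puts each pair within $C\epsilon^{1/4}$ of a pair $(\theta,-\theta)$. The kernel vanishes between two such pairs, because $\mathcal P$ fixes both. Regularity bounds it by $\eta^{-p}\epsilon^{1/4}$.

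Thus the quartic part has norm $O(\eta^{-p}g^{1/128})$, which proves (9). ∎

### D. Dressing by sound waves

The term $g\mathcal V$ acts at the rate $g^2$, which is much larger than the collision rate. It must be treated nonperturbatively.

Split $\mathcal V=\sum_{n\ge1}\mathcal V_n$ smoothly into shells $|q|\simeq\kappa_n=2^{-n}\eta$. Divide the kernel of $\mathcal V_n$ by $-i(\omega_\vartheta+\omega_{\theta-q}-\omega_\theta)$. This defines a skew-adjoint $J_n$ with $[\mathcal L_0,J_n]=-\mathcal V_n$. Its kernel is $O(1/|q|)$, as are all its $\theta$ derivatives. Put

$$\mathcal W=e^{gJ_1}e^{gJ_2}\cdots .$$

This is a finite product. Let $\mathcal W_{\rm lo}$ be the product over the shells with $\kappa_n\le\kappa$.

**Lemma 3.** *On admissible vectors, up to negligible errors, $\mathcal W^{\pm1}$ adds at most $\Delta^{-9}$ soft quanta and shifts each hard $\theta$ by $o(1)$. Moreover,*

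$$(\mathcal L_1+g\mathcal V)\mathcal W=\mathcal W\mathcal L_1+O(g^2\Delta^4),\qquad \|\mathcal WQ_h-Q_h\|+\|[Z,\mathcal W]\|\le Cg\Delta^{25}.\tag{10}$$

*Proof.* For operators $O_\vartheta$ on the hard quanta, the usual creation-operator bound is

$$\Big\|N^{-1/2}\sum\zeta_\vartheta O_\vartheta u\Big\|\le C\Big(N^{-1}\sum\|O_\vartheta\|^2\Big)^{1/2}\|(\mathcal N+1)^{1/2}u\|.\tag{11}$$

Since $\sum_ng\kappa_n^{-1/2}\le Cg\sqrt N\le C\Delta^{-4}$, the term of order $r\ge\Delta^{-9}$ in the expansion of $\mathcal W$ is at most $(C\Delta^{-4}\sqrt r)^r/r!$. These terms are negligible. Each order shifts a hard $\theta$ by at most $2\eta$, and the first claim follows.

Write $\mathcal V_{>n}=\sum_{m>n}\mathcal V_m$. The derivative in $s$ of

$$e^{-sgJ_n}(\mathcal L_0+g\mathcal V_{>n}+sg\mathcal V_n)\,e^{sgJ_n}$$

is unitarily conjugate to $g^2[\mathcal V_{>n}+s\mathcal V_n,J_n]$. The soft factors commute. The commutator of the hard factors gains $O(\kappa_n)$, which cancels the factor $1/|q|$. Normal ordering and (11) then bound this commutator by $C\kappa_n(\mathcal N+1)$.

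Integrating over $0\le s\le 1$ and summing over shells gives an error $Cg^2\eta\Delta^{-10}$. The commutator of $\mathcal W$ with $\mathcal L_1-\mathcal L_0$ is $O(g^3\eta^{-p})$. This proves the first part of (10).

In $J_nQ_h$, the contributions of the two hard quanta have opposite signs, because $\alpha$ is odd. They combine into a factor $h(\theta)-h(\theta-q)=O(q)$. The commutator $[Z,J_n]$ also gains a factor $q$. By (11), both remaining quantities are at most $Cg\eta^{1/2}\Delta^{-5}$. ∎

Write $\mathcal L_1=iE$. The next lemma expresses the fact that two quanta with different velocities interact only briefly, even after dressing.

**Lemma 4.** *For $\Lambda\ge1/N$,*

$$\|\mathcal H_-\mathcal W(\Lambda+|E|)^{-1/2}\|\le C\Delta\sqrt\ell .\tag{12}$$

*Replacing $\mathcal W$ by $[Z,\mathcal W]$ gains a factor $g\Delta^{25}$. Replacing it by $\mathcal W-\mathcal W_{\rm lo}$ gains $\Delta^5$.*

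*Proof.* Label the hard quanta, and let $x_i$ be the position conjugate to $2\theta_i$. It suffices to treat the term $\mathcal H_{12}$ that merges quanta 1 and 2. Put $\rho=1+\eta^2|x_1-x_2|^2$, with distance measured on the ring.

By (T2), $|v_1-v_2|\ge c$ on the support of this term. At fixed $\theta_1+\theta_2$, its kernel is therefore supported on a set of length $O(\eta)$, with $r$th derivative $O(\Delta\eta^{-r})$. Hence $\|\mathcal H_{12}\rho\|\le C\Delta\eta^{1/2}$.

Smoothness in $\theta$ and (11) give $\sum_ng\|\rho^{-1}J_n\rho-J_n\|\le C\eta\Delta^{-9}$. By Gronwall's inequality, $\|\rho^{-1}\mathcal W\rho\|\le C$.

Since $\mathcal W$ barely moves the hard $\theta$'s, we may insert on its right a fixed smooth cutoff $\chi_{12}$ to $|v_1-v_2|\ge c/2$. There $|\partial E/\partial\theta_1|\ge c'$ at fixed $\theta_1+\theta_2$. A Hilbert–Schmidt estimate in the relative coordinate gives, for every real $e$,

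$$\|\rho^{-1}\chi_{12}(\Lambda+|E-e|)^{-1/2}\|^2\le\frac C\eta\,\sup\frac1N\sum_{\theta_1}\frac{\chi_{12}^2}{\Lambda+|E-e|}\le\frac{C\ell}\eta .\tag{13}$$

Multiplying the three bounds gives (12).

For the two variants, Duhamel's formula inserts one factor $g[Z,J_n]$, or one factor $gJ_n$ with $\kappa_n>\kappa$. The weighted norms of these factors sum to $Cg\Delta^{25}$ and $Cg\kappa^{-1/2}\Delta^{-5}=C\Delta^5$, respectively. ∎

### E. Radiated sound does not return

**Lemma 5.** *Let $X$ be a unit vector with three quanta, supported in an interval $I$ of length at most $2T_0$. Let $\Theta=\phi_+[G_+]+\phi_-[G_-]$, with real profiles satisfying $|\partial^rG_\pm|\le C_rg\kappa^r$. Suppose $|G_+|\ge cg$ on an interval $I'$ of length $cT_0$, lying to the right of $I$ at a distance between $cT_0$ and $T_0$. Form $e^{i\Theta}X$ in the Gaussian picture. Then*

$$|\langle Q_f,U(t)\,e^{i\Theta}X\rangle|\le Cg^{1/4},\qquad0\le t\le t_* .$$

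*Proof.* Multiply both profiles by a smooth cutoff that vanishes on $I$ and equals 1 beyond distance $1/g$. Call the resulting phase $\Theta'$, and let $\Theta_I$ be the restriction of $\Theta$ to $I$. Up to $O(g^{1/2})$, the vector is the spatial tensor product $Y\otimes e^{i\Theta'}$, where $Y=e^{i\Theta_I}X$.

The passage between Hermite and Laguerre polynomials acts site by site. By Taylor expansion it changes each factor of $e^{i\Theta'}$ by $O(g^3)$. At a total cost $O(Ng^3)$, we may therefore read $e^{i\Theta'}$ as a function of the true variables. Since $\Theta_I$ has variance $O(\ell^2)$, $Y$ is a polynomial of degree $\ell^4$ up to a negligible error.

Now use the product rule $U(t)(Ye^{i\Theta'})=(U(t)Y)\,e^{iU(t)\Theta'}$.

Put $\tilde y_j=(r_j-\langle r_j\rangle)/g$. The differences $y_j-\tilde y_j$ are independent, centered, and $O(g)$ in $L^4$. Also $\dot{\tilde y}_j=(\nabla w)_j$ exactly. Thus a linear function of $(\tilde y,w)$ with coefficient vector $\mathbf u$ follows the harmonic flow up to $Cgt\|\mathcal L_0\mathbf u\|$ in $L^4$, by stationarity.

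For $\Theta'$ we have $\|\mathcal L_0\mathbf u\|\le Cg^{3/2}$. Together with (4), this gives

$$\|U(t)\Theta'-\Theta'_t\|_4\le Cg^{1/3},$$

where $\Theta'_t$ has its two profiles translated by $\pm t$. Since $\|Q_f\|_4\le C$, Hölder's inequality allows us to replace $U(t)\Theta'$ by $\Theta'_t$.

By Lemma 1, we may also compute $U(t)Y$ from initial data resampled beyond distance $t+cT_0/2$ from $I$. Indeed, on the good event the trajectories differ on $I$ by at most $e^{-1/g}$, while the gradient of $Y$ is at most $e^{\ell^6}$. Hölder's inequality makes the bad event negligible.

The resulting factor is independent of the sites in $I'+t$. Each of the $O(N^2)$ monomials of $Q_f$ involves at most two of those sites. Averaging $e^{i\Theta'_t}$ over the others gives a factor at most $e^{-cg^2T_0}=e^{-c\ell^2}$, which is negligible. ∎

## V. Analytical results

### A. The kinetic equation

**Theorem 1.** *Let $0<\nu<\nu_0$ and $\Delta m=\varepsilon^\nu$, and put $\lambda=\Delta m^2\varepsilon$. For every $h\in\mathcal D$, every weight $f$, and every $\tau<\infty$,*

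$$\lim_{\varepsilon\to0}\ \sup_{N\ge\varepsilon^{-1}\Delta m^{-8}}\ \sup_{0\le t\le\tau/\lambda}\Big|R_{h,f}(t)-(h,f)+\lambda\int_0^tR_{\mathcal Ch,f}(s)\,ds\Big|=0 .\tag{14}$$

In other words, every limit point of the response is a weak solution of $\partial_\tau n=-\mathcal Cn$ with $n(0)=f$.

*Proof.* By density and unitarity we may assume $f\in\mathcal D$. We construct a small correction to $Q_h$ whose time derivative can be evaluated.

*Step 1: the corrected observable.* Let $F=\mathcal H_+Q_h$, $F_s=\mathcal We^{s\mathcal L_1}\mathcal W^*F$, and $\hat{\mathcal H}_\pm=\mathcal W^*\mathcal H_\pm\mathcal W$. Put $\hat{\mathcal H}=\hat{\mathcal H}_+-\hat{\mathcal H}_-$.

Let $\chi_0$ decrease smoothly from 1 to 0 on $[1,1+c_1]$, where the small constant $c_1$ is chosen in Step 3. With $\Lambda=g^2\Delta$, define

$$u_0=g\int_0^\infty\chi_0(s/T_0)\,\mathcal W^*F_s\,ds,\qquad \mathcal E=-\frac g{T_0}\int\chi_0'(s/T_0)\,F_s\,ds,$$

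$$u_1=(\Lambda-\mathcal L_1)^{-1}g\hat{\mathcal H}_+u_0,\qquad u_{n+1}=(\Lambda-\mathcal L_1)^{-1}g\hat{\mathcal H}u_n\quad(1\le n<M).$$

Put $u=Q_h+\sum_{n=0}^Mu_n$. Each application of $\mathcal W^{\pm1}$ or $\mathcal H$ advances the sets $K_n$ by at most one step. Hence all these vectors, and $\mathcal Wu$, are admissible.

The time integral in $u_0$ produces a multiplier bounded by $C/(T_0^{-1}+|E|)$. The one in $\mathcal E$ is smaller by a factor $T_0$. The adjoint of (12) therefore gives

$$\|u_0\|\le C\Delta\ell^{3/2},\qquad\|\mathcal E\|\le Cg^2\Delta .$$

With $B=\Lambda+|E|$, Lemma 4 also gives $g\|B^{-1/2}\hat{\mathcal H}B^{-1/2}\|\le C\sqrt{\Delta\ell}$. It follows that $\|u_n\|\le(C\Delta\ell)^{n/2}\|u_0\|$. In particular,

$$\Lambda\sum_{n\ge1}\|u_n\|+g\|\hat{\mathcal H}u_M\|\le Cg^2\Delta^{5/2}\ell^2=o(\lambda).$$

We have $\mathcal L_1Q_h=\mathcal H_-Q_h=0$ and $\mathcal L_1u_0=\mathcal W^*(\mathcal E-gF)$. Using (10), the sum defining $u$ telescopes:

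$$\mathcal W(\mathcal L_1+g\hat{\mathcal H})u=\mathcal E-g^2\int_0^\infty\chi_0(s/T_0)\,\mathcal H_-F_s\,ds+o(\lambda).\tag{15}$$

The operator $Z$ annihilates $Q_h$ and commutes with $\mathcal L_1$ and $\mathcal H$. The Leibniz rule and Lemmas 3 and 4 thus give $\|Z\mathcal Wu\|\le Cg\Delta^{25}$.

Set $\tilde Q=\mathcal T\mathcal Wu$. Then $\tilde Q=Q_h+o(1)$. By (9) and (10), $\mathcal L\tilde Q$ equals the right side of (15), again up to $o(\lambda)$.

*Step 2: the collision term.* On the support of $\chi_{12}$ the relative velocity does not vanish. Nonstationary phase gives

$$\|\rho^{-1}\chi_{12}e^{s\mathcal L_1}\rho^{-1}\|\le C\eta^{-p}s^{-2},\qquad 1\le s\le2T_0\ll N .$$

By the weighted bounds in the proof of Lemma 4, the same estimate holds for $\|\mathcal H_-F_s\|$. Thus $s>g^{-1/4}$ contributes $o(\Delta^2)$ to the integral in (15).

For smaller $s$, (10) gives $F_s=e^{s\mathcal L_0}F+O(sg\Delta^{-5})$. This error also contributes $o(\Delta^2)$.

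The vector $\int_0^{g^{-1/4}}\mathcal H_-e^{s\mathcal L_0}F\,ds$ has two hard quanta, zero total wave number, and total frequency $O(\eta)$. It is therefore of the form $Q_{h'}$.

By (5), the symmetrized coefficient of $a_1^*a_2^*a_3^*$ in $F$, on resonance, is $-\frac i{3N}\gamma\sum_i\omega_ih(\theta_i)$. On a triad $\sum\tan2\theta_i=\prod\tan2\theta_i$, so (2) gives

$$|\gamma|^2=\frac{\Delta^2}{128}\Big(\prod_i\tan^22\theta_i+o(1)\Big).$$

Poisson summation replaces the sum over the internal mode by an integral, with negligible error. Reflection makes $\mathcal H_-e^{s\mathcal L_0}F$ even in $s$. By (T2), the time integral then produces $\pi\delta(\sum\omega_i)$, uniformly in the external mode.

When we pair with another $Q$, there are six contractions and two mode sums, each of density $N/\pi$. The numerical factor is

$$\frac6{9N^2}\cdot\frac{N^2}{\pi^2}\cdot\frac\pi{128}=\frac1{192\pi}.$$

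Hence $h'=\Delta^2(\mathcal Ch+o(1))$, and

$$\mathcal L\tilde Q=-\lambda Q_{\mathcal Ch}+\mathcal E+o(\lambda).\tag{16}$$

*Step 3: the outgoing term.* The bound on $\|\mathcal E\|$ is larger than $\lambda$. We show instead that $\mathcal E$ is a superposition of vectors covered by Lemma 5.

By Lemma 4, replacing $\mathcal W$ by $\mathcal W_{\rm lo}$ changes $\mathcal E$ by $O(g^2\Delta^6)$.

Fix the values of the commuting variables $\zeta_\vartheta$. On the hard quanta, the remaining generators $gJ_n$ have smooth symbols in $(x_i/N,\theta_i)$. Their $r$th derivatives are $O(\Delta^{-p(r+1)})$ in every Gaussian moment.

The standard product and Egorov formulas [16] apply, with semiclassical parameter $1/N$. Up to $O(g^2\eta^{-p})$, symbols multiply, and $e^{s\mathcal L_1}$ translates each hard quantum by $v_is$ and each sound profile by $\pm s$. The denominator in $J_n$ is $2q(\pm1-v)+O(q^2)$, so $J_n$ integrates the sound field in space. With (4), we obtain

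$$\mathcal W_{\rm lo}e^{s\mathcal L_1}\mathcal W_{\rm lo}^*F=\operatorname{Op}\big(e^{i\Theta}\big)\,e^{s\mathcal L_1}F+O(g^{3/2}),\qquad\Theta=\phi_+[G_+]+\phi_-[G_-].\tag{17}$$

Here $G_\pm$ is the function

$$g\sum_{i=1}^3\frac{\omega_i}{1\mp v_i}\;\mathbf 1\{\text{between }x_i\text{ and }x_i+(\pm1-v_i)s\},\tag{18}$$

smoothed on the scale $1/\kappa\ll T_0$, with its mean $O(gT_0/N)$ subtracted. The error in (17) changes $\mathcal E$ by $O(g^{5/2})$.

The kernel of $F$ is regular, so its three positions lie within $g^{-1/2}$ of one another, up to negligible errors. Use a smooth partition of unity to write $F=\sum_bF^b$. There are $O(N/T_0)$ terms, each localized within $c_1T_0$ of a point $x_b$.

For each $b$, insert into the symbol in (17) a smooth cutoff to the region where

- $|x_i-x_b-v_is|\le3c_1T_0$ for each $i$,
- $|s/T_0-1|\le2c_1$, and
- $(\theta_1,\theta_2,\theta_3)$ lies in a small fixed neighborhood of the relevant triads.

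By nonstationary phase, this changes $\mathcal E$ negligibly.

Choose $c_0>0$ with $|v|\le1-4c_0$ on the hard modes, and take $c_1\ll c_0$. The three hard quanta then lie in

$$I=\{|x-x_b|\le(1-3c_0)T_0\}.$$

For all parameters in the support of the cutoff, the three right-moving intervals in (18) contain

$$I'=x_b+[(1-2c_0)T_0,(1-c_0)T_0]$$

with a margin of order $T_0$. By (T3), $|G_+|\ge cg$ on $I'$.

Expand the cut-off symbol in a Fourier series in $(x/N,\theta,s/T_0)$, and integrate over $s$. The contribution of block $b$ becomes $\sum_{\mathbf n}\Psi_{\mathbf n}X_{\mathbf n}$.

Each $\Psi_{\mathbf n}$ is an average, with bounded weight, of exponentials $e^{i\Theta}$ satisfying Lemma 5. Each $X_{\mathbf n}$ is a three-quantum vector, and $\|X_{\mathbf n}\|\le Cg^2\eta^{-p}$ by (13).

Smoothness of the symbol lets us discard $|\mathbf n|>\eta^{-p}$, for a suitable absolute $p$, at a total cost $o(\lambda)$. The remaining $X_{\mathbf n}$ are supported in $I$ up to negligible errors. Lemma 5 now gives

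$$\sup_{0\le t\le t_*}|\langle Q_f,U(t)\mathcal E\rangle|\le C\eta^{-p}g^{9/4}+o(\lambda)=o(\lambda).\tag{19}$$

*Step 4: conclusion.* Apply $U(t)$ to (16), pair with $Q_f$, and integrate in time. Since $\tau/\lambda\le t_*$ and $\tilde Q=Q_h+o(1)$, unitarity and (19) give (14). ∎

### B. The thermalization time

For a weight $f$ with $(f,f)=1$, let $\xi_f=\inf_{h\in\mathcal D}\|f-\mathcal Ch\|^2$.

**Theorem 2.** *In the regime of Theorem 1, the following statements hold for small $\varepsilon$, uniformly in $N\ge\varepsilon^{-1}\Delta m^{-8}$.*

*(a) For every threshold $\xi\in(\xi_f,1)$,*

$$\frac{c}{\Delta m^2\,\varepsilon}\le T_{eq}(f,\xi)\le\frac{C}{\Delta m^2\,\varepsilon}.\tag{20}$$

*The lower bound holds for every $f$ and every $\xi<1$. If $f$ lies in the closure of $\mathcal C\mathcal D$, then (20) holds for every threshold. For the energy of the optical branch, $\xi_f<1$.*

*(b) For $h\in\mathcal D$, the initial relaxation rate is given by (7):*

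$$\limsup_{\varepsilon\to0}\big|R_{h,h}(\tau/\lambda)-(h,h)+\tau\,(h,\mathcal Ch)\big|\le C\tau^{3/2}.$$

*(c) There is an infinite-dimensional space of weights $h\in\mathcal D$ with $(h,1)=0$ such that $R_{h,h}(\tau/\lambda)\to(h,h)$ for every $\tau$.*

*Proof.* For $h\in\mathcal D$ and $t=\tau/\lambda$, Theorem 1 gives

$$\|U(t)Q_h-Q_h\|^2\le2\tau\|h\|\,\|\mathcal Ch\|+o(1).\tag{21}$$

Approximating $f$ by such an $h$ proves the lower bound in (20). Inserting (21) into the integral in (14) proves (b).

For the upper bound, let $A_t=t^{-1}\int_0^tU(s)\,ds$. Applying (14) with the weight $\mathcal Ch$ gives

$$\|A_tQ_{\mathcal Ch}\|^2=\frac2{t^2}\int_0^t\!\!\int_0^sR_{\mathcal Ch,\mathcal Ch}(s')\,ds'\,ds\le\frac{4\|h\|\,\|\mathcal Ch\|}\tau+o(1).$$

Hence $\|A_tQ_f\|\le\|f-\mathcal Ch\|+C\tau^{-1/2}+o(1)$. This is less than $\sqrt\xi$ for a suitable $h$ and a large fixed $\tau$. Since $\|A_tQ_f\|^2$ is an average of $R_{f,f}$ over $[0,t]$, the threshold is reached by time $t$.

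Suppose $f$ is the normalized indicator of the optical branch. Take a nonzero $h\ge0$ in $\mathcal D$ supported on that branch. Each triad has one optical member, so (7) gives $(f,\mathcal Ch)>0$. Therefore $\xi_f<1$.

For (c), start from the triad with $\sigma=-1$, $\theta_1=\theta_2\in(0,\pi/2)$, and $s_1=(\sqrt3-1)/2$. Take a nearby triad with $\theta_1\ne\theta_2$. By (T1), each of these two modes belongs to exactly one other triad, which has $\sigma=+1$.

By (6), the sines of the two partners in that triad have product at most $-1/2$ and sum at most $-1/4$. One partner, $\theta_i'$, therefore has $\sin\theta_i'<-0.8$. By (T1), it belongs to no further triad. The other partner has sine greater than $0.4$, so it differs from $\theta_1$ and $\theta_2$.

Give $h\sin\theta$ the values $1,-1,-1,1$ at $\theta_1,\theta_2,\theta_1',\theta_2'$, respectively, and the value zero elsewhere. Then $[h]=0$ on every triad.

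Now let the starting triad vary along a short arc on which all four modes avoid $\Xi_{3M+10}$. Multiply by an arbitrary smooth bump along the arc, and symmetrize. This gives an infinite-dimensional space of $h\in\mathcal D$ with $\mathcal Ch=0$. The condition $(h,1)=0$ removes at most one dimension, and (14) proves (c). ∎

## VI. Summary and discussions

We derived the linearized three-phonon Boltzmann equation for the diatomic Toda chain without added noise or a closure assumption. In the regime considered, this proves the exponent $-2$ observed in Ref. [2]. It also determines the dependence on the energy density, $\varepsilon^{-1}$, and the collision rates (7).

Theorem 2(c) qualifies the usual interpretation of the law. Equipartition would erase every fluctuation orthogonal to the total energy. Infinitely many such fluctuations survive for all kinetic times. The three-wave processes of Ref. [3] therefore complete only a first stage of thermalization in this regime. A failure of ergodicity for a different three-wave kinetic equation was found in Ref. [17].

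The results have three limitations.

- They concern linear response, whereas the simulations of Ref. [2] start far from equilibrium.
- The exponent $\nu_0$ is small and has not been optimized. The limit $\Delta m\to0$ at fixed temperature remains open.
- The rates in (7) diverge at the gap, and we have not identified a boundary condition there. We therefore do not claim that the weak solution is unique. Theorem 2 does not require uniqueness.

We expect higher-order collisions to relax the surviving fluctuations, but the time they require is not determined here.
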